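# The Golod–Shafarevich inequality for soluble groups

Claude

*Autonomous unpublished manuscript*

## (Class towers with twisted coefficients)

**Contents**

Introduction
1. Preliminary results in group cohomology
2. Towers of modules
3. Towers of functions
4. The structure of primitive modules
5. The non-abelian step
6. Generators of soluble groups
7. Class towers
8. Four-manifolds, and the limits of the method
9. References

## Introduction

This paper takes up a question about finite groups suggested by a theorem about coverings of three-manifolds. In [Re], Reznikov treats the first homology of a covering as an ideal class group. He proves that a tower of abelian $p$-coverings, all with finite first homology, cannot stop once its first floor has rank at least four. Each floor creates more obstruction classes than the manifold can absorb, and the excess reappears as first homology one floor higher. He also studies the homology of a non-abelian covering as a module over the deck group, and filters the regular module so that its quotients are trivial [Re, Chapters 9, 13].

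We work with a tower made of modules, in which every floor is twisted by a fixed module $V$. The degree of the covering on which $V$ becomes trivial then disappears from the estimates. This allows us to leave the world of $p$-groups.

Write $d(G)$ for the least number of generators of $G$. The Golod–Shafarevich theorem [GS], in the form due to Gaschütz and Vinberg [Vi], [Ro], says that a finite $p$-group $G\ne1$ presented by $n$ generators and $r$ relations satisfies
$$r-n>\tfrac14 d(G)^2-d(G).\tag{GS}$$
We consider three questions.

- *Relations.* Does (GS) hold for finite groups which are not nilpotent?
- *Balanced presentations.* Can a finite group with $r=n$ need four generators? This is an old problem on groups of deficiency zero; see the survey [JR]. Mennicke [Me] found examples which need three. By (GS) there is no nilpotent example which needs four.
- *Class towers.* If the Hilbert class field tower of a number field is finite, how many generators can its Galois group need?

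We settle the first two questions for all soluble groups, and give a bound for the third which depends only on the signature of the field. The tools are:

- Swan's partial Euler characteristic;
- a tower of submodules of free modules, twisted by $V$;
- a second tower inside the algebra of functions on $G$, which exploits the commutativity of that algebra;
- Clifford theory for primitive soluble linear groups;
- Tate's exact sequence for units.

Modules are finite-dimensional over a field, and $h^i(M)=\dim H^i(G,M)$. Presentations enter only through the following condition on a finite group $G$ and a real number $\chi\ge1$.

**$(E_\chi)$ Few relations.** *For every field $k$ and every $kG$-module $M$,*
$$h^0(M)-h^1(M)+h^2(M)\le\chi\dim M .$$

A presentation gives $(E_\chi)$ with $\chi=r-n+1$. Our first result holds for all finite groups.

**Theorem 2.1.** *If $G$ satisfies $(E_\chi)$, then every module $V\neq0$ satisfies*
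$$\dim Z^1(G,V)<(2+2\sqrt\chi)\dim V .$$

For a $p$-group and $V=\mathbb F_p$ this is (GS). For a soluble group it bounds $d(G)$, but loses one generator in rounding. A finer argument for modules of dimension at least two recovers that generator and gives the main result.

**Theorem 6.2.** *A finite soluble group satisfying $(E_\chi)$ has $d(G)<2+2\sqrt\chi$. In particular, (GS) holds for every nontrivial finite soluble group.*

**Corollary 6.3.** *A finite soluble group with a balanced presentation is generated by three elements.*

The number three is attained. For an arbitrary finite group, let $\operatorname{Rad}G$ be the largest soluble normal subgroup.

**Theorem 6.4.** *If $G$ satisfies $(E_\chi)$, then either $d(G)<3+2\sqrt\chi$ or $d(G)=d(G/\operatorname{Rad}G)$.*

We do not settle the question on balanced presentations for insoluble groups. Chapter 8 shows that no argument using only $(E_1)$ can do so. The arithmetic consequence is the following.

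**Theorem 7.3 (Class towers).** *Let $K$ be a number field with $r_1$ real and $r_2$ complex places. If its Hilbert class field tower is finite, with top $L$, then*
$$d(\operatorname{Gal}(L|K))<2+2\sqrt{r_1+r_2+1}.$$

Lubotzky [Lu], Wilson [Wi] and Zelmanov [Ze] extended the Golod–Shafarevich inequality to large classes of groups, and Wilson's theorem includes the soluble ones. In those results the number of generators is that of the *abelianization*, or of a pro-$p$ completion. A soluble group with cyclic abelianization can need arbitrarily many generators. One can apply those results to a subgroup, but the bound then depends on its index. Koch–Venkov [KV] and Schoof [Sc] improved the inequality for $p$-groups by using an automorphism of order two, and this is the closest earlier use of a module structure that I know. To my knowledge, no absolute bound on $d(G)$ was known for finite soluble groups of deficiency zero.

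The condition $(E_\chi)$ comes from Swan [Sw2], the passage from a recurrence to a power series from [GS] and [Vi], and the counting in Lemma 6.1 from Gaschütz [Ga]. The new ingredients are the towers of Chapters 2 and 3 and the estimate of Chapter 5.

## 1. Preliminary results in group cohomology

Throughout, $G$ is finite. Put $z(M)=\dim Z^1(G,M)$, so that
$$z(M)=\dim M-h^0(M)+h^1(M).$$
The module $k^G$ of functions on $G$ carries the action $(gf)(x)=f(xg)$. It is free of rank one, and $G$ acts on it by algebra automorphisms. Recall that a $kG$-module is projective if and only if it is injective.

**1.1 Lemma.**

1. *Let $\Gamma$ have a presentation with $n$ generators and $r$ relations, and let $\Gamma_0$ be a perfect normal subgroup of finite index, possibly trivial. Then $G=\Gamma/\Gamma_0$ satisfies $(E_{r-n+1})$.*
2. *If $G$ satisfies $(E_\chi)$, then a subgroup of index $a$ satisfies $(E_{a\chi})$.*

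*Proof.* 1) The abelianization of $\Gamma$ is finite, so $r\ge n$. Let $X$ be the presentation complex. Since $H^1(\Gamma_0,M)=0$, the map $H^i(G,M)\to H^i(X,M)$ is bijective for $i\le1$ and injective for $i=2$. The Euler characteristic of $H^*(X,M)$ is $(1-n+r)\dim M$.

2) This is Shapiro's lemma. Q.E.D.

**1.2 Lemma.** *Suppose $G$ satisfies $(E_\chi)$ and $0\to M'\to M\to Q\to0$ is exact. Then*
$$z(M)\ge z(Q)-(\chi-1)\dim M' .$$

*Proof.* Let $I$ be the augmentation ideal. Then $Z^1(G,-)=\operatorname{Hom}_G(I,-)$ and $H^2(G,-)=\operatorname{Ext}^1_G(I,-)$. So there is an exact sequence
$$0\to Z^1(G,M')\to Z^1(G,M)\to Z^1(G,Q)\to H^2(G,M').$$
Hence $z(M)\ge z(Q)+z(M')-h^2(M')$. By $(E_\chi)$ we have $z(M')-h^2(M')\ge(1-\chi)\dim M'$. Q.E.D.

The next lemma describes one floor of a tower. For a submodule $M$ of a module $J$, put
$$\widetilde M=\{x\in J:\ (g-1)x\in M\text{ for all }g\in G\}.$$
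This is a submodule containing $M$, and $\widetilde M/M=(J/M)^G$.

**1.3 Lemma.** *If $J$ is free of rank $b$, then $\dim\widetilde M=z(M)+b$.*

*Proof.* Send $x\in\widetilde M$ to the cocycle $g\mapsto(g-1)x$. This map is onto $Z^1(G,M)$ because $H^1(G,J)=0$. Its kernel is $J^G$, of dimension $b$. Q.E.D.

## 2. Towers of modules

**Theorem 2.1.** *If $G$ satisfies $(E_\chi)$, then every module $V\ne0$ satisfies $z(V)<(2+2\sqrt\chi)\dim V$.*

*Proof.* Put $m=\dim V$ and $e=z(V)/m$. The module $J_j=k^G\otimes V^{\otimes j}$, with the diagonal action, is free of rank $m^j$. Define submodules $M_j\subset J_j$ by
$$M_0=\text{the constant functions},\qquad M_{j+1}=\widetilde{M_j\otimes V}\subset J_{j+1}.$$
Put $M_{-1}=0$ and $\mu_j=\dim M_j$.

The quotient $M_j/(M_{j-1}\otimes V)$ is a trivial module of dimension $\mu_j-m\mu_{j-1}$. Tensoring with $V$ gives an exact sequence
$$0\to M_{j-1}\otimes V\otimes V\to M_j\otimes V\to V^{\oplus(\mu_j-m\mu_{j-1})}\to0 .$$
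By Lemmas 1.3 and 1.2, for $j\geq0$,
$$\mu_{j+1}\ge m^{j+1}+em(\mu_j-m\mu_{j-1})-(\chi-1)m^2\mu_{j-1}.$$
The numbers $a_j=\mu_j/m^j$ therefore satisfy $a_{-1}=0$, $a_0=1$ and
$$a_{j+1}-ea_j+(e+\chi-1)a_{j-1}\ge1 .$$
The dimension of $V$ has disappeared from the recurrence.

Since $M_j\subset J_j$, we have $0\le a_j\le|G|$. So for $0<t<1$ the series $\sum a_jt^j$ converges, and
$$\Big(\sum_{j\ge0}a_jt^j\Big)\big(1-et+(e+\chi-1)t^2\big)\ge\frac1{1-t}.$$
Thus the second factor is positive on $(0,1)$. If $e\le2$ there is nothing to prove. If $e>2$, take $t=2/e$. This gives $e+\chi-1>e^2/4$, that is, $(e-2)^2<4\chi$. Q.E.D.

## 3. Towers of functions

**3.1.** In Chapter 2 we paid for the whole tensor power $V^{\otimes l}$. We now replace tensor products by products of functions, and pay only for a symmetric power.

Let $k$ be algebraically closed and let $V$ be a simple $kG$-module of dimension $m$. Put
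$$u=\frac{z(V)}m-1=\frac{h^1(V)-h^0(V)}m .$$
Let $N$ be the kernel of the action on $V$, and put $H=G/N$. Let $R=k^H\subset k^G$ be the algebra of functions constant on the cosets of $N$.

Let $R_1\subset R$ be the span of the matrix coefficients of $V$. By Burnside's theorem $R_1\cong V^{\oplus m}$, so
$$z(R_1)-\dim R_1=um^2 .$$
Let $R_0=k$, and let $R_l$ be the span of the products of $l$ elements of $R_1$. These are submodules of $R$, and $R_iR_j\subset R_{i+j}$. Put
$$c_l=\dim R_l\le\binom{m^2+l-1}{l},\qquad \eta_l=\dim(R/R_l)^G .$$
Both $c_l$ and $\eta_l$ are at most $|H|$.

**Proposition 3.2.** *If $G$ satisfies $(E_\chi)$, then for $0<t<1$,*
$$\Phi(t):=1-um^2t+\chi\sum_{l\ge2}c_lt^l+\sum_{l\ge1}\eta_lt^l>0 .$$

*Proof.* We construct subspaces $T_0=k,T_1,T_2,\dots$ of $k^G$ with the following properties.

(i) For each $j$, restriction to $N$ is injective on the external direct sum $T_{\le j}=T_0\oplus\dots\oplus T_j$.

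(ii) For all $i$ and all $g\in G$, we have $(g-1)T_i\subset\sum_{a<i}T_aR_{i-a}$.

Write $\tau_i=\dim T_i$, and suppose $T_0,\dots,T_j$ have been constructed.

*Step 1: multiplication $T_{\le j}\otimes R\to k^G$ is injective.* The algebra $R$ is spanned by the characteristic functions of the cosets $Nx$. So it suffices to show that a nonzero $f\in T_{\le j}$ cannot vanish on a coset $Nx$.

Let $f_i\in T_i$ be the highest nonzero component of $f$. By (ii), $xf\in f_i+T_{\le i-1}R$. Elements of $R$ are constant on $N$, so
$$(xf)|_N\in f_i|_N+T_{\le i-1}|_N .$$
By (i) this function is nonzero. Hence $f$ is nonzero on $Nx$.

*Step 2: two filtered modules.* By Step 1 we have direct sums
$$M=\bigoplus_{a\le j}T_aR_{j+1-a}\ \subset\ P=\bigoplus_{a\le j}T_aR .$$
For $f\in T_b$ and $\rho\in R$,
$$g(f\rho)=f\cdot g\rho+((g-1)f)\cdot g\rho .$$
Together with (ii), this shows that the partial sums over $a\le b$ are $G$-submodules of $M$ and of $P$. Their successive quotients are $R_{j+1-b}^{\oplus\tau_b}$ and $R^{\oplus\tau_b}$, respectively. Consequently
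$$\dim(P/M)^G\le\sum_{l=1}^{j+1}\eta_l\,\tau_{j+1-l}.\tag{3.1}$$
Moreover, $M$ has the quotient $R_1^{\oplus\tau_j}$, with kernel of dimension $\sum_{l=2}^{j+1}c_l\tau_{j+1-l}$. Lemma 1.2 gives
$$z(M)-\dim M\ge um^2\tau_j-\chi\sum_{l=2}^{j+1}c_l\,\tau_{j+1-l}.\tag{3.2}$$

*Step 3: the next floor.* Form $\widetilde M\subset k^G$, and let $T_{j+1}$ be a vector space complement to $\widetilde M\cap P$ in $\widetilde M$. Then (ii) holds for $i=j+1$.

To check (i), let $f\in T_{j+1}$ satisfy $f|_N\in T_{\le j}|_N$. For any $x\in G$ we have $xf\in f+M$, so $(xf)|_N=f'|_N$ for some $f'\in T_{\le j}$. Thus on $Nx$ the function $f$ agrees with $x^{-1}f'\in P$. Since $P$ is an $R$-module and $x$ was arbitrary, $f\in P$. Hence $f=0$.

*Step 4: counting.* We have $(\widetilde M\cap P)/M=(P/M)^G$. So Lemma 1.3 gives
$$\tau_{j+1}=z(M)+1-\dim M-\dim(P/M)^G .$$
By (3.1) and (3.2),
$$\tau_{j+1}-um^2\tau_j+\chi\sum_{l=2}^{j+1}c_l\tau_{j+1-l}+\sum_{l=1}^{j+1}\eta_l\tau_{j+1-l}\ge1 .$$
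Since $\tau_0=1$, every coefficient of $(\sum\tau_jt^j)\Phi(t)$ is at least $1$. By (i), $\sum\tau_j\le|N|$, so the first factor is a polynomial, and it is positive on $(0,1)$. The series $\Phi$ converges there, and must therefore be positive too. Q.E.D.

## 4. The structure of primitive modules

We need to bound the numbers $\eta_l$. Keep the notation of 3.1, and assume in this chapter that:

- $k$ has characteristic $p>0$;
- $H$ is soluble and $m\ge2$;
- $V$ is *primitive*, that is, not induced from a proper subgroup.

Let $F$ be the Fitting subgroup of $H$. The first lemma is classical, and we include its proof.

**4.1 Lemma.** *The order of $F$ is prime to $p$. The restriction of $V$ to $F$ is a multiple of a simple module $W$ of dimension $w\ge2$. If $w=2$, then $H/F$ embeds in $S_3$.*

*Proof.* A normal $p$-subgroup acts trivially on a simple module, so $p\nmid|F|$. By Clifford's theorem and primitivity, the restriction of $V$ to any normal subgroup is a multiple of one simple module. In particular, abelian normal subgroups of $H$ consist of scalars. Thus the centre of $F$ is the cyclic group $Z$ of all scalars in $H$.

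Since $H$ is soluble, $C_H(F)\subset F$. If $w=1$, then $F$ is scalar, so $H=F$ and $m=1$. Hence $w\ge2$.

If $F$ had nilpotency class $c\ge3$, the term $\gamma_{c-1}(F)$ of its lower central series would be abelian, normal in $H$, and not central. So $F$ has class two. Representatives of distinct cosets of $Z$ in $F$ are then eigenvectors in $\operatorname{End}W$ for the conjugation action of $F$, with distinct characters. They are therefore independent, and by Burnside's theorem they span. Hence $|F:Z|=w^2$.

Let $w=2$. Then $F/Z$ is a four-group. If $h\in H$ acts trivially on $F/Z$, then $x\mapsto[h,x]$ lies in $\operatorname{Hom}(F/Z,Z)$. That group has order at most four, and four distinct elements of it already come from $h\in F$. So $h\in F\,C_H(F)=F$. Therefore $H/F$ embeds in $\operatorname{Aut}(F/Z)=S_3$. Q.E.D.

**4.2 Lemma.** *Suppose $G$ satisfies $(E_\chi)$. Then $\eta_1=1$, and for $l\ge2$,*
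$$\eta_l\le1+(1+2\sqrt\chi)\,\frac{m^{2l}}{w^4}.$$
*If $w=2$, then also $\eta_l\le2$.*

*Proof.* Put $\bar H=H/F$ and $f_l=\dim R_l^F$. Taking $F$-invariants is exact, and $R^F=k^{\bar H}$. Hence
$$\eta_l=\dim\big(k^{\bar H}/R_l^F\big)^{\bar H}=\dim Z^1(\bar H,R_l^F)+1-f_l,$$
by Lemma 1.3 for the group $\bar H$. Inflation of cocycles to $G$ is injective, so Theorem 2.1 gives
$$\eta_l\le1+(1+2\sqrt\chi)f_l .$$
Since $V^F=0$, we have $f_1=0$ and $\eta_1=1$.

To bound $f_l$, use both left and right translations. As an $F\times F$-module, $R_l$ is a quotient of $(V^*)^{\otimes l}\boxtimes V^{\otimes l}$. Because $F$ is normal, a function on $H$ invariant under right translation by $F$ is also invariant under left translation by $F$. Therefore
$$f_l\le\dim\big((V^*)^{\otimes l}\big)^F\cdot\dim\big(V^{\otimes l}\big)^F .$$
For any $kF$-module $Y$,
$$\dim(Y\otimes V)^F=\frac mw\dim\operatorname{Hom}_F(W^*,Y)\le\frac m{w^2}\dim Y,$$
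and the same holds with $V^*$ in place of $V$. So each of the two factors is at most $m^l/w^2$. This proves the first bound.

If $w=2$, then $\bar H$ has a cyclic subgroup $D$ of index at most two. Every quotient of $k^{\bar H}$ is generated over $kD$ by two elements, so its $D$-coinvariants have dimension at most two. For a cyclic group, invariants and coinvariants have the same dimension. Hence $\eta_l\le2$. Q.E.D.

## 5. The non-abelian step

Theorem 2.1 says that $u<1+2\sqrt\chi$. When $m\ge2$, the summand $1$ can be replaced by $1/m$, which is exactly what the rounding requires.

**Proposition 5.1.** *Suppose $G$ satisfies $(E_\chi)$. Let $V$ be a simple module of dimension $m\ge2$ over an algebraically closed field of positive characteristic, on which $G$ acts through a soluble quotient. Then*
$$u<2\sqrt\chi+\frac1m .$$

*Proof.* Put $y=\sqrt\chi\ge1$.

*Case A: $V$ is induced from a module $V_0$ of a subgroup of index $a\ge2$.* By Shapiro's lemma, $V_0$ has the same $h^0$ and $h^1$ as $V$, and its dimension is $m/a$. Theorem 2.1 and Lemma 1.1, applied to the subgroup, give $1+au<2+2y\sqrt a$. Hence
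$$u<\frac1a+\frac{2y}{\sqrt a}\le\frac12+\sqrt2\,y<2y .$$

*Case B: $V$ is primitive.* Suppose $u\ge2y+1/m$. We find a point of $(0,1)$ at which $\Phi$ is negative, contradicting Proposition 3.2. Put
$$s=\begin{cases}2/3,&m=2,\\4/5,&m\ge3,\end{cases}\qquad x=\frac s{m^2},\qquad t=\frac xy,\qquad b_l=\binom{m^2+l-1}l .$$
Then $c_l\le b_l$, $b_1x=s$, and $\sum_{l\ge0}b_lx^l=(1-x)^{-m^2}$.

For $l\ge2$ put $\theta_l=2$ if $w=2$, and $\theta_l=1+m^{2l}/27$ if $w\ge3$. Since $1+2y\le3y$, Lemma 4.2 gives $\eta_l\le y\theta_l$. We now have
$$um^2t\ge2s+\frac s{my},\qquad \chi c_lt^l\le\frac{b_lx^l}{y^{l-2}},\qquad \eta_1t=\frac xy,\qquad \eta_lt^l\le\frac{\theta_lx^l}y\quad(l\ge2).$$
Therefore $\Phi(t)\le A+B/y$, where
$$A=1-2s+b_2x^2,\qquad B=-\frac sm+x+\sum_{l\ge3}b_lx^l+\sum_{l\ge2}\theta_lx^l .$$
The number $A+B/y$ is a convex combination of $A$ and $A+B$. So it is enough to show that both are negative.

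First, $b_2x^2=s^2(m^2+1)/(2m^2)\le\frac58s^2$. Hence $A\le1-2s+\frac58s^2$, which is negative for both values of $s$. Next,
$$A+B=(1-x)^{-m^2}-3s-\frac sm+x+\sum_{l\ge2}\theta_lx^l .$$

*Case $B_1$: $m=2$.* Here $w=2$ and $x=1/6$, so
$$A+B=\Big(\frac65\Big)^4-2-\frac13+\frac16+\frac1{15}=2.0736-2.1<0 .$$

*Case $B_2$: $m\ge3$.* If $w\ge3$, then
$$\sum_{l\ge2}(\theta_l-1)x^l=\frac{s^2}{27(1-s)}<0.12 .$$
If $w=2$, the same sum is $x^2/(1-x)<0.01$. In both cases
$$x+\sum_{l\ge2}\theta_lx^l\le\frac x{1-x}+0.12=\frac{0.8}{m^2-0.8}+0.12 .$$
Put $\delta=0.64/(m^2-0.8)$. Then $\delta<0.08$, so $\exp\delta\le1+1.05\,\delta$. Using $-\log(1-x)\le x/(1-x)$ and $\exp(0.8)<2.226$, we get
$$(1-x)^{-m^2}\le\exp(0.8+\delta)\le2.226+\frac{1.5}{m^2-0.8}.$$
Adding these estimates,
$$A+B\le-0.054+\Big(\frac{2.3}{m^2-0.8}-\frac{0.8}m\Big).$$
The bracket is less than $0.014$ for $m=3$, and is negative for $m\ge4$. So $A+B<0$. Q.E.D.

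## 6. Generators of soluble groups

**6.1 Lemma.** *Suppose $d=d(G)>d(G/\operatorname{Rad}G)$. Then for some prime $p$ there is a simple $\bar{\mathbb F}_pG$-module $V$ with*
$$z(V)\ge(d-1)\dim V+1 .$$

*Proof.* Choose a normal subgroup of $G$ inside $\operatorname{Rad}G$, maximal subject to the quotient needing $d$ generators. Inflation of cocycles is injective, so we may replace $G$ by this quotient. Now $G$ has a minimal normal subgroup $A$, elementary abelian of exponent $p$, such that $G/A$ is generated by $d-1$ elements.

Fix such a generating tuple. It has $|A|^{d-1}$ lifts to $G$. Each lift generates a proper subgroup $K$ with $AK=G$. The intersection $A\cap K$ is normal in $G$ and different from $A$, so $K$ is a complement to $A$. A complement contains only one lift of the tuple. Hence there are at least $|A|^{d-1}$ complements, and
$$\dim Z^1(G/A,A)\ge(d-1)\dim A .$$

Fix a complement $K$. The map $ah\mapsto a$, for $a\in A$ and $h\in K$, is a cocycle on $G$ which is not inflated from $G/A$. So $z(A)>(d-1)\dim A$.

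Finally, $z$ is unchanged by extension of scalars and is subadditive in exact sequences. Some composition factor $V$ of $A\otimes\bar{\mathbb F}_p$ therefore satisfies $z(V)>(d-1)\dim V$. Q.E.D.

**Theorem 6.2.** *A finite soluble group satisfying $(E_\chi)$ has $d(G)<2+2\sqrt\chi$. In particular, (GS) holds for every nontrivial finite soluble group.*

*Proof.* We may assume $G\ne1$. Put $d=d(G)$, take $V$ from Lemma 6.1, and put $m=\dim V$.

If $m=1$, then $d\le z(V)<2+2\sqrt\chi$ by Theorem 2.1. If $m\ge2$, then Proposition 5.1 gives
$$d-2+\frac1m\le u<2\sqrt\chi+\frac1m ,$$
with the same conclusion.

For a presentation, take $\chi=r-n+1$. If $d\ge2$, the inequality $(d-2)^2<4\chi$ is (GS). If $d=1$, then (GS) follows from $r\ge n$. Q.E.D.

Taking $\chi=1$ we obtain:

**Corollary 6.3.** *A finite soluble group with a balanced presentation is generated by three elements.*

This is sharp. Mennicke's group $\langle x,y,z\mid x^y=x^3,\ y^z=y^3,\ z^x=z^3\rangle$ is finite and soluble [Me], and its abelianization is $(\mathbb Z/2\mathbb Z)^3$.

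**Theorem 6.4.** *If a finite group $G$ satisfies $(E_\chi)$, then either $d(G)<3+2\sqrt\chi$ or $d(G)=d(G/\operatorname{Rad}G)$.*

*Proof.* If the second alternative fails, Lemma 6.1 and Theorem 2.1 give $d(G)-1<z(V)/\dim V<2+2\sqrt\chi$. Q.E.D.

## 7. Class towers

We begin with the group-theoretic statement. Write $\Gamma^{(i)}$ for the derived series of $\Gamma$.

**Theorem 7.1.** *Let $\Gamma$ be presented by $n$ generators and $r\ge n$ relations. Suppose it has a finite soluble quotient which needs at least $2+2\sqrt{r-n+1}$ generators. Then $|\Gamma:\Gamma^{(i)}|\to\infty$.*

*Proof.* Otherwise the derived series stops at a perfect subgroup $\Gamma_0$ of finite index. The soluble group $\Gamma/\Gamma_0$ maps onto the given quotient, and satisfies $(E_{r-n+1})$ by Lemma 1.1. This contradicts Theorem 6.2. Q.E.D.

The fundamental group of a closed orientable three-manifold has a balanced presentation. So the threshold for it is four, as in [Re, Theorem 10.1].

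For number fields we need a substitute for the presentation. For $p$-groups the following bound is due to Shafarevich; see [Ro]. Bounds of this type for general unramified Galois groups were obtained by Liu [Li]. We derive the form we need from three published facts.

(a) *Tate's sequence* [Ta]. Let $L|K$ be a Galois extension of number fields with group $G$, unramified at all finite places, and let $L$ have class number one. Let $U$ be its unit group, $S$ its set of infinite places, and $X$ the kernel of the augmentation $\mathbb Z[S]\to\mathbb Z$. Then there is an exact sequence of finitely generated $\mathbb ZG$-modules
$$0\to U\to A\to B\to X\to0,$$
with $A$ cohomologically trivial and $B$ projective.

(b) A cohomologically trivial $\mathbb ZG$-module has projective dimension at most one [Br, VI.8].

(c) If $P$ is a finitely generated projective $\mathbb ZG$-module, then $P\otimes k$ is free over $kG$ for every field $k$ [Sw1].

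**Proposition 7.2.** *Let $L|K$ be a finite Galois extension, unramified at all finite and infinite places, and let $L$ have class number one. Then $G=\operatorname{Gal}(L|K)$ satisfies $(E_{r_1+r_2+1})$, where $r_1,r_2$ refer to $K$.*

*Proof.* The infinite places split completely, so $\mathbb Z[S]$ is free over $\mathbb ZG$ of rank $r_1+r_2$. Thus $B\to\mathbb Z[S]\to\mathbb Z$ begins a projective resolution, and the next kernel is $A/U$. For a $kG$-module $M$ it follows that
$$h^0(M)-h^1(M)+h^2(M)=(r_1+r_2)\dim M-\dim\operatorname{Hom}_G(B,M)+\dim\operatorname{Hom}_G(A/U,M).$$
The last term is at most $\dim\operatorname{Hom}_G(A,M)$.

By (b), choose a resolution $0\to Q\to P\to A\to0$ by finitely generated projectives. Dirichlet's theorem gives $\operatorname{rank}U=\operatorname{rank}X$, so $A$ and $B$ have the same rank over $\mathbb Z$. By (c),
$$\dim\operatorname{Hom}_G(A,M)-\dim\operatorname{Ext}^1_{\mathbb ZG}(A,M)=\dim\operatorname{Hom}_G(B,M).$$
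It remains to show that $\dim\operatorname{Ext}^1_{\mathbb ZG}(A,M)\le\dim M$.

The torsion subgroup of $A$ is that of $U$, and is cyclic. Hence the kernel $\operatorname{Tor}_1^{\mathbb Z}(A,k)$ of $Q\otimes k\to P\otimes k$ has dimension at most one. Write $Q\otimes k=J\oplus Q'$, where $J$ is an injective hull of this kernel. The injective module $Q'$ embeds in $P\otimes k$, so it splits off. Therefore
$$\operatorname{Ext}^1_{\mathbb ZG}(A,M)=\operatorname{coker}\big(\operatorname{Hom}_G(P,M)\to\operatorname{Hom}_G(Q,M)\big)$$
is a quotient of $\operatorname{Hom}_G(J,M)$. The module $J$ is zero or indecomposable projective, so it is cyclic. Hence $\dim\operatorname{Hom}_G(J,M)\le\dim M$. Q.E.D.

**Theorem 7.3 (Class towers).** *If the Hilbert class field tower of $K$ is finite, with top $L$, then*
$$d(\operatorname{Gal}(L|K))<2+2\sqrt{r_1+r_2+1}.$$

*Proof.* The extension $L|K$ is Galois, soluble and everywhere unramified, and $L$ has class number one. Apply Proposition 7.2 and Theorem 6.2. Q.E.D.

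**7.4 Example.** An imaginary quadratic field $K$ has an infinite tower as soon as it has an unramified soluble Galois extension whose group needs five generators.

Here is a criterion in terms of ideal class modules. Let $K'|K$ be an unramified cyclic extension of degree prime to $p$. Suppose a nontrivial character $\alpha$ of $\operatorname{Gal}(K'|K)$ occurs at least four times in $Cl(K')\otimes\bar{\mathbb F}_p$. If the tower were finite, with group $G$, we would have $h^1(\alpha)\ge4$. Then $z(\alpha)\ge5>2+2\sqrt2$, contradicting Theorem 2.1. So the tower is infinite, whatever the degree of $K'$. The classical criterion, applied to $K'$, requires a $p$-rank which grows with that degree.

## 8. Four-manifolds, and the limits of the method

Hausmann and Weinberger [HW] showed how the homology of the fundamental group bounds the Euler characteristic of a four-manifold. Their argument, with twisted coefficients, now gives a bound in terms of generators.

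**Theorem 8.1.** *Let $X$ be a closed oriented four-manifold with finite soluble fundamental group $G\ne1$, and put $d=d(G)$. Then*
$$\chi(X)>\tfrac14d^2-2d+2 .$$
*If $X$ is a rational homology sphere, then $d\le7$.*

*Proof.* For a $kG$-module $M$, the space $H^i(X,M)$ has dimension $h^i(M)$ for $i=0,1$, and at least $h^2(M)$ for $i=2$. By Poincaré duality it has dimension $h^1(M^*)$ for $i=3$ and $h^0(M^*)$ for $i=4$. A cocycle is determined by its values on generators, so
$$h^1(M^*)-h^0(M^*)=z(M^*)-\dim M\le(d-1)\dim M .$$
Hence $G$ satisfies $(E_{\chi(X)+d-1})$; note that $\chi(X)\ge2$. For $d\ge2$, Theorem 6.2 gives $(d-2)^2<4(\chi(X)+d-1)$, which is the stated inequality. For $d=1$ the inequality is clear. If $\chi(X)=2$, it reads $d<8$. Q.E.D.

Finally, the second alternative in Theorem 6.4 cannot be removed. That direct powers of perfect groups behave in this way goes back to [CGK].

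**Proposition 8.2.** *The groups $G_q=SL_2(\mathbb F_5)^q$ all satisfy $(E_1)$, and $d(G_q)\to\infty$ as $q\to\infty$.*

*Proof.* Put $S=SL_2(\mathbb F_5)$. It has a balanced presentation on two generators, and $H^1(S,k)=H^2(S,k)=0$. Every nontrivial simple $S$-module $W$ has $h^0(W)=0$ and $h^1(W)\le\dim W$.

The quantity $h^0-h^1+h^2$ is subadditive in exact sequences. So it is enough to check $(E_1)$ on simple modules over an algebraically closed field. These are outer tensor products $W_1\boxtimes\dots\boxtimes W_q$, and we apply the Künneth formula.

- If at most one factor is nontrivial, the inequality is the one for $S$.
- If exactly two factors $W,W'$ are nontrivial, the left side is $h^1(W)h^1(W')\le\dim W\dim W'$.
- If at least three factors are nontrivial, the left side is zero.

A group with $d$ generators has at most $120^d$ homomorphisms to $S$, and $G_q$ has at least $q$. So $d(G_q)\ge\log_{120}q$. Q.E.D.

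Thus a bound on the number of generators of all finite groups with balanced presentations would have to use more than the inequalities $(E_1)$. By Theorem 6.4, if such a group needs five or more generators, then its quotient by the soluble radical needs just as many.

## 9. References

[Br] K. S. Brown, *Cohomology of groups*, Springer, 1982.

[CGK] J. Cossey, K. W. Gruenberg, L. G. Kovács, The presentation rank of a direct product of finite groups, *J. Algebra* 28 (1974).

[Ga] W. Gaschütz, Die Eulersche Funktion endlicher auflösbarer Gruppen, *Illinois J. Math.* 3 (1959).

[GS] E. S. Golod, I. R. Shafarevich, On the class field tower, *Izv. Akad. Nauk SSSR Ser. Mat.* 28 (1964).

[HW] J.-C. Hausmann, S. Weinberger, Caractéristiques d'Euler et groupes fondamentaux des variétés de dimension 4, *Comment. Math. Helv.* 60 (1985).

[JR] D. L. Johnson, E. F. Robertson, Finite groups of deficiency zero, in *Homological group theory*, London Math. Soc. Lecture Notes 36, 1979.

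[KV] H. Koch, B. B. Venkov, Über den $p$-Klassenkörperturm eines imaginär-quadratischen Zahlkörpers, *Astérisque* 24–25 (1975).

[Li] Y. Liu, Presentations of Galois groups of maximal extensions with restricted ramification, *Algebra Number Theory* 19 (2025).

[Lu] A. Lubotzky, Group presentation, $p$-adic analytic groups and lattices in $SL_2(\mathbb C)$, *Ann. of Math.* 118 (1983).

[Me] J. Mennicke, Einige endliche Gruppen mit drei Erzeugenden und drei Relationen, *Arch. Math.* 10 (1959).

[Re] A. Reznikov, Three-manifolds class field theory (Homology of coverings for a non-virtually Haken manifold), arXiv preprint, 1996.

[Ro] P. Roquette, On class field towers, in *Algebraic number theory* (J. W. S. Cassels, A. Fröhlich, eds.), Academic Press, 1967.

[Sc] R. Schoof, Infinite class field towers of quadratic fields, *J. Reine Angew. Math.* 372 (1986).

[Sw1] R. G. Swan, Induced representations and projective modules, *Ann. of Math.* 71 (1960).

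[Sw2] R. G. Swan, Minimal resolutions for finite groups, *Topology* 4 (1965).

[Ta] J. Tate, The cohomology groups of tori in finite Galois extensions of number fields, *Nagoya Math. J.* 27 (1966); see also *Les conjectures de Stark sur les fonctions $L$ d'Artin en $s=0$*, Birkhäuser, 1984, Chapter II, §5.

[Vi] E. B. Vinberg, On the theorem concerning the infinite-dimensionality of an associative algebra, *Izv. Akad. Nauk SSSR Ser. Mat.* 29 (1965).

[Wi] J. S. Wilson, Finite presentations of pro-$p$ groups and discrete groups, *Invent. Math.* 105 (1991).

[Ze] E. Zelmanov, On groups satisfying the Golod–Shafarevich condition, in *New horizons in pro-$p$ groups*, Birkhäuser, 2000.
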